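\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\hC}{\widehat{\CC}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\fil}{fill}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Boundaries of Rotation Domains\\ and the Maximal Entropy Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the boundary of a Siegel disk or Herman ring of a rational map
is always a null set for the maximal entropy measure. We deduce that if there
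are infinitely many Fatou components and one is completely invariant, then
all the others have null boundaries. The main step is to show that, on the
closure of any rotation domain, the closest return iterates converge
uniformly to the identity.
\end{abstract}

\section{Introduction}\label{s1}

Throughout, $R$ is a rational map of degree $d\ge2$, with Fatou set $\F$,
Julia set $\J$, and maximal entropy measure $\lambda$. This measure is
ergodic and has support $\J$. Consequently \cite[Theorem 1.1]{HT}, if an
iterate of $R$ maps a component $\cO$ of $\F$ onto a periodic component $U$,
then
\begin{equation}\label{dich}
\lambda(\pa\cO)=0\quad\text{or}\quad \pa U=\J .
\end{equation}

Suppose $\F$ has infinitely many components, one of which, $\cO_1$, has
$\lambda(\pa\cO_1)\ne0$. The main theorem of Hawkins and Taylor \cite{HT}
says that $\cO_1$ is completely invariant, and is the only such component,
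provided that $\J$ is disconnected, or that $R$ is hyperbolic or, more
generally, geometrically finite. They reach the same conclusion when $\J$ is
connected and locally connected and some component is completely invariant.
In each case their proof passes through the property
\begin{equation}
\text{some component of $\F$ is completely invariant under an iterate of $R$.}
\tag{C}
\end{equation}
Plainly (C) is necessary for the conclusion. We show that it is sufficient,
and that rotation domains (Siegel disks and Herman rings) need no hypothesis
at all.

\begin{theorem}\label{main}
\textup{(i)} If an iterate of $R$ maps a Fatou component $\cO$ onto a
rotation domain, then $\lambda(\pa\cO)=0$.

\textup{(ii)} Suppose $\F$ has infinitely many components and \textup{(C)}
holds. Then exactly one component $\cO_1$ has $\lambda(\pa\cO_1)\ne0$. It is
completely invariant under $R$, and $\pa\cO_1=\J$.
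\end{theorem}

Since $\F$ has $0$, $1$, $2$ or infinitely many components, this settles the
question for polynomials.

\begin{corollary}\label{poly}
If $R$ is a polynomial and $\F$ does not have exactly two components, then
$\lambda(\pa\cO)=0$ for every bounded Fatou component $\cO$.
\end{corollary}

In view of \eqref{dich}, the difficulty is to show that the boundary of a
rotation domain cannot be all of $\J$. We prove more.

\begin{theorem}\label{rigid}
Let $U=R(U)$ be a Siegel disk or a Herman ring, and let $q_n$ be the
denominators of the convergents of its rotation number $\alpha$. Then
\begin{equation}\label{conv}
R^{q_n}\longrightarrow \mathrm{id}\quad\text{uniformly on }\overline U .
\end{equation}
\end{theorem}

Nothing is assumed about $\alpha$ or about the critical orbits. Let
$\mathcal H$ denote Herman's class of rotation numbers, those for which every
analytic circle diffeomorphism is analytically linearizable.

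\begin{corollary}\label{cor}
For $U$ as in Theorem \ref{rigid}, $R$ is injective on $\overline U$, and
$\pa U$ contains no repelling periodic point. If $U$ is a Siegel disk and
$\alpha\in\mathcal H$, then $\pa U$ contains a critical point.
\end{corollary}

\begin{proof}
If $x,x'\in\overline U$ and $R(x)=R(x')$, then $x=\lim R^{q_n}(x)=x'$.
If $p\in\pa U$ were a repelling periodic point, there would be $c>0$ such that
$\diam R^n(Y)\ge c$, for all large $n$, whenever $Y\ni p$ is a nondegenerate
continuum. Since $\overline U$ contains arbitrarily small such $Y$, this
contradicts \eqref{conv}. Finally, for a Siegel disk with
$\alpha\in\mathcal H$, Herman's theorem (\cite{H}; see \cite[\S1]{CR}) states
that $R$ is not injective on any neighborhood of $\pa U$. As $R$ is injective
on $\pa U$ itself, it has a critical point there.
\end{proof}

The last assertion is the conjecture stated in \cite[\S1]{CR}. It was proved
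in \cite{H} for unicritical polynomials, and in \cite{CR} for polynomials
with two critical values.

Several special cases of our results are known. Zhang \cite{Z} showed that
bounded type Siegel disks of rational maps are quasidisks. Dudko and Lyubich
\cite{DL} proved uniform pseudo-Siegel bounds for quadratic polynomials,
which give injectivity on $\overline U$ for every rotation number. Dudko, Luo
and Zhang \cite{DLZ} recently extended these bounds to the multicritical
class of Zakeri polynomials. For polynomials, then, our conclusions overlap
with this work, which gives much finer geometric information. The point of
Theorem \ref{rigid} is that it covers every rational map. Roesch and Yin
\cite{RY} showed that bounded attracting and parabolic components of
polynomials are Jordan domains, which gives that part of Corollary
\ref{poly}.

Our ``walls'' below are modeled on the pseudo-Siegel disks of \cite{DL}, from
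which we also take the strategy of working from deep levels to shallow ones.
They are also related to the quasi-invariant curves that P\'erez-Marco
\cite{PM} used to prove convergence of the type \eqref{conv} on hedgehogs
near which the map is univalent. The estimates here are different. They rest
on the fact that the complement of the first $t$ critical iterates has
hyperbolic area $O(t)$.

We do not prove that (C) follows from the existence of a component with
$\lambda(\pa\cO_1)\neq0$. That is Makienko's conjecture; see \cite{CMMR,Ok}.
By Theorem \ref{main}, the only case left open is that of an attracting or
parabolic basin with boundary $\J$, for a map failing (C). In that case $\J$
would be an indecomposable continuum \cite{CMMR}.

We set up the metrics in \S\ref{s2}, study annuli on which $R^{q_m}$ is near
the identity in \S\ref{s3}, and construct the walls in \S\ref{s4}. Theorem
\ref{rigid} is proved in \S\ref{s5}, and Theorem \ref{main} in \S\ref{s6}.
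An appendix gives two examples.

\section{Hyperbolic length and area}\label{s2}

In \S\S\ref{s2}--\ref{s5}, $U$ is as in Theorem \ref{rigid} and $K$ is a
component of $\pa U$, so $K$ is a nondegenerate continuum. Fix an invariant
circle $A\subset U$. Conjugate so that $\infty$ is a point of $U$ separated
from $K$ by $A$, and let $\Omega$ be the bounded component of
$\CC\setminus A$. The annulus $U\cap\Omega$ is foliated by invariant circles
$A_s$, $0<s<1$, which approach $K$ as $s\to1$. Let $\Delta_s$ be the
component of $\hC\setminus A_s$ containing $\infty$. Unless otherwise
specified, distances are Euclidean. Positive constants $C,c$ depend only on
$R$ and these choices, and may change from line to line. Put
\[
\Omega_t=\{z: R^j(z)\in\Omega\ \text{ for }0\le j\le t\}.
\]
The sets $R^{-t}(A)$ increase, accumulate on all of $\J$, and miss
$\Omega_t$. Hence
\begin{equation}\label{dense}
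\sup_{z\in K}\dist(z,\CC\setminus\Omega_t)\longrightarrow0\quad(t\to\infty).
\end{equation}

For a bounded connected set $Y$, open or compact, let $\fil Y$ be the union
of $Y$ and the components of $\hC\setminus Y$ not containing $\infty$. Two
disjoint such sets, both open or both compact, have disjoint or nested fills.
Fix $0<\xi<\frac1{10}\diam K$ such that the $3\xi$-neighborhood of $K$ lies
in $\Omega$ and contains no pole of $R$. Let $V$ be the
$2\xi$-neighborhood of $K$. Call $Y$ \emph{small} if $\diam Y<\xi$ and
$\dist(Y,K)<\xi$. By the maximum principle and induction,
\begin{equation}\label{fill}
Y,R(Y),\dots,R^t(Y)\text{ small}\ \Longrightarrow\
\fil Y\subset\Omega_t,\quad R^t(\fil Y)\subset\fil R^t(Y).
\end{equation}
If moreover $Y$ is a Jordan curve on which $R^t$ is injective, then $R^t$ is
univalent inside $Y$, by the argument principle.

Let $P_t$ be the set of points $R^i(z)$ with $z$ critical and $1\le i\le t$.
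Let
\[
S_t=\{z\in\Omega_t: R^j(z)\notin P_t\ \text{ for }0\le j\le t\}.
\]
Write $\rho_t$ for the hyperbolic density of $\Omega\setminus P_t$, and
$\sigma_t$ for that of (each component of) $S_t$. Both increase with $t$, and
$\sigma_t\ge\rho_t\ge c$. By the Schwarz lemma, $R^j:S_t\to S_{t-j}$ does not
increase lengths.

We use the standard \emph{two-point estimate}: if a plane domain omits two
points within $Cr$ of $z$ that are at least $r/C$ apart, then its hyperbolic
density at $z$ is at least $c/r$. Apply it on dyadic annuli around $z$, using
\eqref{dense} and the connectedness of $K$. For each fixed $\ell$, we obtain:
\begin{equation}\label{tiny}
\begin{gathered}
\text{the diameter of a path through $z$ of $\sigma_t$-length $\le\ell$}\\
\text{tends uniformly to $0$ as $t\to\infty$ and $\dist(z,K)\to0$.}
\end{gathered}
\end{equation}

We also have
\begin{equation}\label{GB}
\int_V\rho_t^2\le Ct\qquad(t\ge1).
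\end{equation}
Indeed, the distributional Laplacian of $\log\rho_t$ on $\Omega$ is
$\rho_t^2$ minus a mass $2\pi$ at each point of $P_t\cap\Omega$. Test this
against a fixed cutoff function equal to $1$ on $V$, and use
$c\le\rho_t\le2/\dist(\cdot,P_t\cup A)$ and $\#P_t\le(2d-2)t$.

Write $\area_N(Y)=\int_{Y\cap S_N}\sigma_N^2$.

\begin{lemma}\label{area}
Let $1\le N'\le N$, and let $Y\subset\Omega_{2N}$ be open, with
$R^j(Y)\subset V$ for $N\le j<N+N'$. Suppose each point of $V$ equals
$R^j(z)$ for at most $\nu$ pairs $(j,z)$, with $z\in Y$ and $j$ in this
range. Then $\area_N(Y)\le C\nu N/N'$.
\end{lemma}

\begin{proof}
For such $j$, let $G$ be a component of $R^{-j}(\Omega\setminus P_{3N})$
meeting $Y$. For $i\le N$, the connected set $R^i(G)$ meets $\Omega$ and
avoids $A\cup P_N$. Thus $G\subset S_N$. Since
$R^j:G\to\Omega\setminus P_{3N}$ is a covering,
$\sigma_N\le(\rho_{3N}\circ R^j)\,|(R^j)'|$ almost everywhere on $Y$. Square,
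integrate, sum over $j$, and apply \eqref{GB}.
\end{proof}

We need a distance that ignores the cusps of $S_t$. A \emph{loop} is a closed
rectifiable curve in $S_t$ of diameter less than $\xi$. Let $\dd_t(x,x')$ be
the infimum of the total $\sigma_t$-length of finitely many loops whose fills
have connected union containing $x$ and $x'$. Set $\dd_t(x,x)=0$. Then
$\dd_t$ satisfies the triangle inequality and increases with $t$. If we keep
only the loops with maximal fills, their union is connected, so they can be
traversed as one closed curve. Any connected set of diameter greater than
$\xi$ that meets one of the fills must meet this curve.

\begin{lemma}\label{LA}
\textup{(a)} If $Y\subset\Omega_N$ is a round disk of diameter less than
$\xi$, then the concentric disk of half the radius has $\dd_N$-diameter at
most $C\area_N(Y)^{1/2}$.

\textup{(b)} Let $t\ge N$ and $\ell\ge1$. Let $\gamma$ be a closed curve of
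$\sigma_t$-length at most $\ell$, whose $2$-neighborhood $Y$ in the metric
$\sigma_t$ has Euclidean diameter less than $\xi$. Then $\fil\gamma$ has
$\dd_N$-diameter at most $1+C(\ell\area_N(Y))^{1/2}$.
\end{lemma}

\begin{proof}
For (a), apply the Cauchy--Schwarz inequality to the concentric circles
between the two disks.

For (b), use the collar lemma to fix $\mu\in(0,1)$ with the following
property. Each component of the part of $S_t$ with injectivity radius less
than $\mu$ is an annulus or a punctured disk, and its outer boundary is a
loop of length at most $1$. If one of these loops encloses $\gamma$, we are
done. Otherwise, $\gamma$ meets the outer boundary of every thin component
that it enters. Take the outermost of these finitely many boundaries, add
them to $\gamma$, and delete the parts of $\gamma$ inside them. This gives a
continuum $\gamma'$ in the thick part, within $\sigma_t$-distance $1$ of
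$\gamma$, with $\fil\gamma\subset\fil\gamma'$.

Take a maximal $\mu/4$-separated subset of $\gamma'$. It has at most $C\ell$
points, since $Y$ has $\sigma_t$-area at most $C\ell$. The balls $B_i$ of
radius $\mu/2$ about these points are embedded, lie in $Y$, and have bounded
overlap. As in (a), $B_i$ contains a concentric circle of radius greater than
$\mu/4$ and $\sigma_N$-length at most $C\area_N(B_i)^{1/2}$. The circles with
maximal fills form one loop, whose fill contains $\gamma'$. Summing by
Cauchy--Schwarz gives the result.
\end{proof}

\section{Tame annuli}\label{s3}

We use three parameters, chosen in this order: $\eps>0$ is small, $s_0<1$ is
close to $1$, and the \emph{level} $m$ is large. Constants $C,c,M,M_i$ depend
on none of them, while $C_\eps$ may depend on $\eps$.

Write $Q=q_m$, $q=q_{m-1}$, and $\|x\|=\dist(x,\mathbb Z)$. Recall that
$q_{n+2}\ge2q_n$, and that
\begin{equation}\label{cf}
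\|p\alpha\|>\|q\alpha\|>\max\big(\|Q\alpha\|,\,1/(2Q)\big)
\qquad(0<p<Q,\ p\ne q).
\end{equation}
The points $j\alpha$, $0\le j<Q$, cut $\mathbb R/\mathbb Z$ into arcs with
lengths between $1/(2Q)$ and $2/Q$. In a suitable orientation, the successor
of $j\alpha$ is $j^+\alpha$, where $j^+=(j+q)\bmod Q$.

Let $u_t(z)\ge0$ be the largest radius of an open disk about $z$ that lies in
$\Omega_t$ and on which $R^t$ is injective. This function is $1$-Lipschitz in
$z$ and nonincreasing in $t$. On compact subsets of $U\cap\Omega$ it has a
positive lower bound independent of $t$. By \eqref{dense},
\begin{equation}\label{usmall}
u_t(z)\le\dist(z,K)+o(1)\quad(t\to\infty),\ \text{ uniformly in }z.
\end{equation}
Put $u=u_Q$. By our choice of parameters, we may assume that $u$ and
$\dist(\cdot,K)$ are as small as we wish on $\bigcup_{s\ge s_0}A_s$. Write
$w_j=R^j(w)$, and
\[
B_w(a)=\{z:|z-w|\le a\,u(w)\},\qquad
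\phi(w)=\frac{\max(|w_q-w|,\,|w_Q-w|)}{u(w)} .
\]

Let $X$ be the union of the circles $A_s$ over an interval $[s_0,s_1]$ or
$[s_0,1)$, and put $X^a=\bigcup_{w\in X}B_w(a)$. We call $X$ \emph{tame} (at
level $m$) if
\[
|w_Q-w|\le\eps\,u(w)\quad\text{for all }w\in X.
\]

\begin{lemma}\label{tame}
Let $X$ be tame, $w\in X$, and $0\le j\le20Q$.

\textup{(a)} $|R^Q(z)-z|\le\eps'u(w)$ on $B_w(0.9)$, where $\eps'\to0$ as
$\eps\to0$.

\textup{(b)} $X^{1/2}\subset\Omega_{22Q}$, and $R^j$ is injective on
$X^{1/2}$. If $z\in X^{1/2}$ and $R^j(z)\in A_s$, where $A_s\subset X$ or
$s<s_0$, then $z\in A_s$.

\textup{(c)} There is $M$ such that, for $0<a\le1/2$,
\[
B_{w_j}(a/M)\subset R^j(B_w(a))\subset B_{w_j}(Ma).
\]

\textup{(d)} The domain $\Omega\setminus P_Q$ omits two points of $B_w(200)$
that are at least $u(w)/200$ apart. Hence $\rho_Q\ge c/u(w)$ on $B_w(1/2)$.
\end{lemma}

\begin{proof}
(a) Rescale $B_w(1)$ to the unit disk. Then $R^Q$ is univalent there, and is
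within $2\eps$ of the identity on a path in $X$ from $0$ to $\{|z|=1/2\}$.
The claim follows from compactness of univalent functions and the identity
theorem.

(b) Take $\eps'\le10^{-3}$. Iterating (a) shows that
$B_w(0.8)\subset\Omega_{22Q}$. It also shows that, for $k\le22$, the map
$R^{kQ}$ is injective on this disk and moves its points by at most
$k\eps'u(w)$. Suppose $z\in B_w(1/2)$ and $z'\in B_{w'}(1/2)$ have the same
image under $R^{22Q}$, where $u(w')\le u(w)$. Then
$|z-z'|\le44\eps'u(w)$, so $z'\in B_w(0.8)$ and $z'=z$. This proves
injectivity, and with it the last assertion when $A_s\subset X$.

Now let $s<s_0$ and $z\in B_w(1/2)$. The disk $B_w(0.6)$ contains the point
$R^{20Q}(z)$ of $A_s$. If it also met $K$, then \eqref{dense} would give
$u(w)=o(1)$, which is impossible for large $m$. So the disk lies in $U$, and
$z\in A_s$.

(c) The Koebe one-quarter theorem on $B_w(0.8)$ gives
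$u(w_j)\ge\frac15|(R^j)'(w)|u(w)$. Apply the same inequality at $w_j$ to
$R^{20Q-j}$. Since $|(R^{20Q})'(w)|\ge\frac12$ and $u(w_{20Q})\le2u(w)$, we
get $u(w_j)\le20|(R^j)'(w)|u(w)$. Now use the Koebe distortion theorem.

(d) Rescale so that $w=0$ and $u(w)=1$, and suppose the assertion fails. Then
$\{|z|<199\}\subset\Omega$. Let $h$ be the branch of $R^{-Q}$ on
$\{|z|<0.8\}$ that is close to the identity. Its continuations within
$\Omega$ take values in $\Omega_Q$, because $R(A)=A$. If $h$ extended to
$\{|z|<10\}$, the one-quarter theorem would give $u(w)\ge2$. So there is
$b\in P_Q$ with $|b|<10$, and the annulus
$\Sigma=\{1/100<|z-b|<50\}$ misses $P_Q$.

Continue $h$ in $\Sigma$, starting from a disk of radius $1/10$ in
$\{|z|<1/2,\ |z-b|>1/10\}$. If $h$ were not single valued, it would be
univalent on a sector of angle $3\pi$ in the universal cover of $\Sigma$,
centered on this disk. As $\eps\to0$, such functions would converge to the
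covering projection, contrary to Hurwitz's theorem. Thus $h$ is univalent on
$\Sigma$, and close to the identity on $\{|z-b|=30\}$. The image $\gamma$ of
this circle encloses $\{|z|\le2\}$, and $R^Q$ is injective on $\gamma$. For
$i\le Q$ the map $R^i\circ h$ is univalent on $\Sigma$. By (c) and Koebe
distortion, $R^i(\gamma)\subset B_{w_i}(C)$, so $R^i(\gamma)$ is small. Now
\eqref{fill} and the sentence after it give $u(w)\ge2$, a contradiction.
\end{proof}

We record two consequences. By (b) and (c), for $w\in X$ and $j\le20Q$,
\begin{equation}\label{phi}
\phi(w)/C\le\phi(w_j)\le C\phi(w)\quad
\text{if }\min(\phi(w),\phi(w_j))\le c.
\end{equation}
Next, let $w,w'\in X$ and $0\le j,j',k<Q$, and put $k'=(k+j'-j)\bmod Q$.
Applying $R^{Q+k-j}$, and then using tameness to remove multiples of $Q$, we
get
\begin{equation}\label{move}
w'_{j'}\in B_{w_j}(C\eps)\ \Longrightarrow\ w'_{k'}\in B_{w_k}(C'\eps).
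\end{equation}

The rotation enters through the next lemma.

\begin{lemma}\label{cross}
Let $X$ be tame, $w\in X$, and $1\le p\le3Q$. Let $\tau\subset X^{1/2}$ be a
continuum containing $w$ and $w_p$, and put
$T_j=R^j(\tau)\cup R^{j+p}(\tau)$. If $0\le j,j'\le Q$ and
$\|(j-j')\alpha\|<\|p\alpha\|$, then $T_j\cap T_{j'}\ne\emptyset$.
\end{lemma}

\begin{proof}
Take the least $s$ such that $\tau$ meets $A_s$, and take
$v\in\tau\cap A_s$. By Lemma \ref{tame}(b), the continuum $T_j$ lies in the
closed Jordan domain $\hC\setminus\Delta_s$. It contains the boundary points
$v_j$ and $v_{j+p}$. For $j\ne j'$, the hypothesis implies that the pairs
$\{v_j,v_{j+p}\}$ and $\{v_{j'},v_{j'+p}\}$ separate each other on $A_s$. So
the two continua meet.
\end{proof}

\begin{corollary}\label{sep}
Let $X$ be tame, $w\in X$, and $\phi(w)\ge a$, where $0<a\le\eps$. Then the
disks $B_{w_j}(ca)$, for any $Q$ consecutive indices $j$ in $[0,20Q]$, are
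pairwise disjoint.
\end{corollary}

\begin{proof}
Suppose two of them meet. By Lemma \ref{tame}(b,c), $\tau=B_w(Cca)$ contains
$w_p$ for some $0<p<Q$. For this $\tau$ we have $T_j\subset B_{w_j}(C'ca)$.
By \eqref{cf} and Lemma \ref{cross}, $T_0$ meets both $T_Q$ and $T_q$ (the
latter trivially if $p=q$). Hence $\phi(w)\le C''ca$. The constant $C''$ does
not depend on $c$, so this is false when $c$ is small.
\end{proof}

\section{Walls}\label{s4}

As $m\to\infty$, $\phi\to0$ uniformly on compact subsets of $U\cap\Omega$.
Call $m$ \emph{free} if $\phi<\eps$ on $\bigcup_{s\ge s_0}A_s$, and in that
case let $X_m$ be this whole annulus. Otherwise, let $s_m>s_0$ be the least
$s\ge s_0$ with $\max_{A_s}\phi=\eps$, and put
$X_m=\bigcup_{s_0\le s\le s_m}A_s$. In both cases,
\begin{equation}\label{both}
X_m\text{ is tame at level $m$ and at level $m-1$.}
\end{equation}

For the rest of this section, $m$ is not free. Choose $y\in A_{s_m}$ with
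$\phi(y)=\eps$, and put
\[
E_j=R^j(B_y(M_1\eps))\subset B_{y_j}(C\eps),\qquad0\le j\le7Q .
\]
Here $M_1$ is chosen so that
\begin{equation}\label{adj}
\|(j-j')\alpha\|\le2/Q\ \Longrightarrow\ [y_j,y_{j'}]\subset E_j .
\end{equation}
This is possible by Lemma \ref{tame}(c), since such indices are connected by
a bounded number of moves $\pm q$, $\pm Q$, and $\phi\le\eps$ on $X_m$. In
particular, the $E_j$ with $j<kQ$ (for a given $k\le7$) and $j\alpha$ in a
given arc have connected union.

The \emph{wall} is the continuum $\Gamma_m=\bigcup_{j<Q}E_j$. Let $D_m$ be
the union of $\Gamma_m$ and the component of $\hC\setminus\Gamma_m$
containing $\infty$. This is a continuum, with $\pa D_m\subset\Gamma_m$.
Since $s_m\to1$, \eqref{usmall} gives
\begin{equation}\label{near}
\max_j\big(\diam E_j+\dist(E_j,K)\big)\longrightarrow0\quad(m\to\infty).
\end{equation}
Hence, for each fixed $s$, we have $\overline\Delta_s\subset D_m$ for large
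$m$.

Let $\Pi(w)$ be the closed polygon with edges $[w_j,w_{j^+}]$, $0\le j<Q$. If
$w$ lies in a tame annulus and $\phi(w)\le a\le\eps$, then by \eqref{phi} the
$j$th edge lies in $B_{w_j}(Ca)$. For $w\in A_{s_0}$ and large $m$, $\Pi(w)$
is uniformly close to $A_{s_0}$ traversed once. It therefore winds once
around each point outside $\Delta_{s_0}\cup X_m^\eps$.

\begin{lemma}\label{inside}
We have $D_m\subset\Delta_{s_0}\cup X_m^{M_2\eps}$ for some constant $M_2$,
and $\diam\Gamma_m\ge\frac12\diam K$.
\end{lemma}

\begin{proof}
Choose $M_2\ge1$ so that $X_m^{M_2\eps}$ contains $\Gamma_m$ and every
$\Pi(w)$, $w\in X_m$. If $z\notin\Delta_{s_0}\cup X_m^{M_2\eps}$, the winding
number of $\Pi(w)$ about $z$ does not depend on $w\in X_m$. So
$\Pi(y)\subset\Gamma_m$ separates $z$ from $\infty$. This proves the first
assertion. The second follows because, by \eqref{dense}, every point of $K$
is within $o(1)$ of such a $z$.
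\end{proof}

Pieces of the wall with distant angles are hyperbolically far apart.

\begin{proposition}\label{far}
Let $\ell\ge1$, and let $m$ be large in terms of $\ell$. If a path $\beta$ of
$\sigma_{8Q}$-length at most $\ell$ joins $E_a$ to $E_b$, where
$0\le a<b<2Q$, then
\[
\|(b-a)\alpha\|\le e^{C_\eps\ell}/Q .
\]
\end{proposition}

\begin{proof}
Put $r(z)=\min_{j<Q}\big(|z-y_j|+u(y_j)\big)$. This function is
$1$-Lipschitz, $r\ge u$, and $r(y_j)=u(y_j)$ for $j<Q$. We claim that
\begin{equation}\label{rhor}
\rho_Q(z)\ge c/r(z).
\end{equation}
Write $r=r(z)$, with the minimum attained at $j$. If some $y_i$ within $4r$
of $z$ has $u(y_i)\ge r/1000$, apply Lemma \ref{tame}(d) at $y_i$ and the
two-point estimate. Otherwise, follow $\Pi(y)$ from $y_j$. Either
$\diam\Gamma_m\le7r$, and $\rho_Q\ge c$ suffices, or we reach a vertex with
$3r\le|y_i-z|\le4r$. In the latter case Lemma \ref{tame}(d) gives omitted
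points within $r/5$ of $y_i$ and of $y_j$, and the two-point estimate
applies. This proves \eqref{rhor}.

Measure $r$-distances with the metric $|dz|/r(z)$. Each $E_j$ has
$r$-diameter at most $1$. Let $\omega(\theta)$ be the largest $r$-distance
between $y_j$ and $y_{j'}$, for $j,j'<3Q$ with $\|(j-j')\alpha\|\le\theta$.
By \eqref{adj}, to bound $\omega(\theta)$ up to an additive constant, it is
enough to treat pairs with $\|(j-j')\alpha\|<\theta$ taken from one block of
$Q$ consecutive indices in $[0,7Q]$. We show that
\begin{equation}\label{omega}
\omega(\|(b-a)\alpha\|)\le C\ell .
\end{equation}

First suppose $\beta\subset X_m^{1/2}$. In this case we allow $b<3Q$, and
assume only that $\beta$ has $\sigma_{7Q}$-length at most $\ell$. Apply Lemma
\ref{cross} with $\tau=E_a\cup\beta\cup E_b$, $w=y_a$ and $p=b-a$. The
iterates of $\beta$ that occur have $\rho_Q$-length at most $\ell$. So, by
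\eqref{rhor}, each $T_j$ has $r$-diameter at most $C\ell$. Since
$y_{a+j}\in T_j$, we obtain \eqref{omega}.

In general, let $D'\subset D_m$ be the component of the complement of
$\bigcup_{i<3Q}E_i$ containing $\infty$. For $j<Q$, the path $R^j(\beta)$
joins $E_{a+j}$ to $E_{b+j}$ and has $\sigma_{7Q}$-length at most $\ell$. It
misses $\Delta_{s_0}$, by \eqref{tiny} and \eqref{near}. By Lemma
\ref{inside}, each of its excursions into $D'$ lies in $X_m^{1/2}$. Such an
excursion joins some $E_{a'}$ to some $E_{b'}$. Replace it by the union of
the $E_i$, $i<3Q$, with $i\alpha$ in the shorter closed arc between
$a'\alpha$ and $b'\alpha$. By the first case, this union has $r$-diameter at
most $C\ell$.

After all these replacements, and after adding $E_{a+j}$ and $E_{b+j}$, we
have a continuum $T'_j$ that misses $D'$ and has $r$-diameter at most
$C\ell$. As in the proof of Lemma \ref{cross}, there are $s$ and $v\in A_s$
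such that every $E_i$ misses $\Delta_s$ and contains $v_i$. Thus
$\Delta_s\subset D'$, and $T_j'$ joins $v_{a+j}$ to $v_{b+j}$ outside
$\Delta_s$. Hence $T_j'$ meets $T'_{j'}$ whenever
$\|(j-j')\alpha\|<\|(b-a)\alpha\|$. This proves \eqref{omega}.

Put $\theta=\|(b-a)\alpha\|$. At least $\theta Q/2-1$ indices $j<Q$ satisfy
$\|j\alpha\|\le\theta$. For each of them, \eqref{omega} and the Lipschitz
property of $r$ give
\[
|y_j-y|\le e^{C\ell}u(y),\qquad e^{-C\ell}u(y)\le u(y_j)\le e^{C\ell}u(y).
\]
The disks $B_{y_j}(c\eps)$ are disjoint, by Corollary \ref{sep}. Comparing
Euclidean areas gives $\theta Q\le C\eps^{-2}e^{C\ell}$.
\end{proof}

Next we show that a tame annulus cannot extend far beyond the wall.

\begin{proposition}\label{step}
If $X$ is tame at level $m$, then $\dd_{10Q}(z,D_m)\le C_\eps$ for all
$z\in X^{M_2\eps}$.
\end{proposition}

\begin{proof}
We may assume $X\supset X_m$. Let $\delta=c_1\eps$, where the constant $c_1$
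is fixed in Step 2. Call $x\in X$ \emph{slow} if $\phi(x)\le\delta$. A
\emph{hop} is a pair $w,w'\in X$ with $w'\in B_w(C\eps)$.

\smallskip
\emph{Step 1. Each $w\in X$ is joined to a slow point by at most $k=C_\eps$
hops.}
By \eqref{phi}, there is $\delta'=\delta/C$ such that $\phi(x)\le\delta'$
makes every $x_j$, $j<Q$, slow. We may assume $\phi(w)>\delta'$. Follow an
arc in $X$ from $w$ to $A_{s_0}$, stopping at the first point $w^*$ where
$\phi=\delta'$. For $x$ on this arc, put
$G(x)=\bigcup_{j<Q}B_{x_j}(c\delta')$. By Corollary \ref{sep} and Lemma
\ref{tame}(d), $G(x)$ has $\rho_Q$-area at least $c\delta^2Q$.

Put $w^0=w$, and let $w^{i+1}$ be the last point of the arc for which
$G(w^{i+1})$ meets $G(w^i)$. The sequence advances strictly until it reaches
$w^*$, and the sets $G(w^i)$ with $i$ even are disjoint. By \eqref{GB}, it
has at most $C\delta^{-2}$ terms. Using \eqref{move} successively, replace
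each $w^i$, $i\ge1$, by one of its first $Q$ iterates, so that consecutive
points form hops. The last point is slow.

\smallskip
\emph{Step 2. If $x$ is slow, then $\Pi(x)$ meets $D_m$.}
Let $Z$ consist of the points outside $\Delta_{s_0}$ that either lie outside
$\Omega_Q$ or are critical for $R^Q$. It misses $X^{1/2}$. Consider a closed
polygon with at most $4k+4$ edges, each lying in a disk $B_w(C\eps)$ with
$w\in X$. Its first $Q$ images are small, since $s_0$ is chosen after $\eps$,
and $R^Q$ is injective on it. Applying \eqref{fill} to the Jordan curves that
it contains, we see that it has winding number zero about each point of $Z$.

If slow points $x,x'$ are joined by at most $2k+1$ hops, then the images of
these hops express $\Pi(x)-\Pi(x')$ as a sum of $Q$ such polygons. By Step 1
and the connectedness of $X$, the polygons of all slow points therefore have
the same winding numbers about $Z$. The points of $A_{s_0}$ are slow, so
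$\Pi(x)$ winds once around each point of $Z$.

Let $W$ be the unbounded component of $\CC\setminus\Pi(x)$, with
$\overline\Delta_{s_0}$ removed. We have shown that
$\overline W\subset\Omega_Q$, and that $g=R^Q$ has no critical point in
$\overline W$. Near $\overline W$, the functions
\[
\kappa_1=\frac{|g'|}{\dist(g,A)},\qquad
\kappa_i=\Big|\frac{g^{(i)}}{i!\,g'}\Big|^{1/(i-1)}\quad(i\ge2)
\]
have subharmonic logarithms, and
\begin{equation}\label{kappa}
1/(10u)\le\sup_i\kappa_i\le C/u .
\end{equation}
The upper bound follows from the Koebe theorems and Cauchy's estimates. For
the lower bound, suppose $\kappa_i(z)\le1/a$ for all $i$. The Taylor series
gives $|g'/g'(z)-1|<1/4$ on the disk of radius $a/10$ about $z$. So $g$ maps
this disk univalently into $\Omega$, and $u(z)\ge a/10$.

Suppose $\Pi(x)$ misses $D_m$. Then $y\in W$. On
$\pa W\subset\Pi(x)\cup A_{s_0}$ we have $|R^p(z)-z|\le C\delta u(z)$, for
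$p=q$ and $p=Q$. Apply the maximum principle to each function
$\kappa_i(z)|R^p(z)-z|$. With \eqref{kappa}, this gives
$\eps=\phi(y)\le C\delta$, which is false if $c_1$ is small.

\smallskip
\emph{Step 3.} If $x$ is slow, then by Step 2 either $x\in D_m$ or $\Pi(x)$
meets $\Gamma_m$. In both cases $B_x(C\eps)$ meets $D_m$; in the second, this
follows from \eqref{move}. So by Step 1, a point
$z\in X^{M_2\eps}\setminus D_m$ is joined to $D_m$ by a chain of at most
$k+1$ disks $B_w(C\eps)$, of which only the last can have a slow center. Stop
at the first disk that meets $D_m$. It meets $\Gamma_m$, so we can replace it
by a larger disk $B_{y_j}(C'\eps)$. By \eqref{phi}, every center $w$ now has
$\phi(w)\ge c\delta$.

For such $w$, Lemma \ref{tame} and Corollary \ref{sep} show that the
univalent images $R^j(B_w(2C'\eps))$, $10Q\le j<11Q$, have bounded overlap.
Lemma \ref{area}, with $N=10Q$ and $N'=Q$, and Lemma \ref{LA}(a) now bound
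the $\dd_{10Q}$-diameter of each disk of the chain by a constant.
\end{proof}

\section{Rotation domains}\label{s5}

From now on $\eps$ and $s_0$ are fixed, and constants may depend on them.
Write $\dd^{(n)}=\dd_{10q_n}$. Proposition \ref{step} loses a constant at
each level. The next result keeps these losses from accumulating.

\begin{proposition}\label{contract}
There is $C_0$ such that, for each $\ell\ge1$, the following holds for all
large $n$. If $m\ge n+C_0\ell$ is not free, then
\[
\dd^{(m)}(z,D_m)\le\ell\ \Longrightarrow\ \dd^{(n)}(z,D_m)\le C_0\sqrt\ell .
\]
\end{proposition}

\begin{proof}
Assume $z\notin D_m$, and put $Q=q_m$, $N=10q_n$. A connected set joining $z$
to $D_m$ meets $\Gamma_m$, and $\diam\Gamma_m>\xi$. By the remarks before
Lemma \ref{LA}, there is a closed curve $\gamma$ of $\sigma_{10Q}$-length at
most $\ell+1$, with $z\in\fil\gamma$, passing through a point $z'\in E_a$ for
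some $a<Q$.

We may assume $2N<Q$. For $0\le j\le2N$, let $Y_j$ be the open ball of radius
$\ell+4$ about $R^j(z')\in E_{a+j}$, in the metric $\sigma_{10Q-j}$. Then
$R(Y_j)\subset Y_{j+1}$. For large $n$ every $Y_j$ is small, by \eqref{tiny}
and \eqref{near}. Proposition \ref{far} provides $\theta=e^{C\ell}/Q$ such
that, for $i<2Q$,
\begin{align*}
Y_j\cap Y_{j'}\ne\emptyset&\ \Longrightarrow\ \|(j-j')\alpha\|\le\theta,\\
Y_j\cap E_i\ne\emptyset&\ \Longrightarrow\ \|(i-a-j)\alpha\|\le\theta .
\end{align*}
Since $2N<q_{n+10}$, for $j\ne j'$ we have
$\|(j-j')\alpha\|>1/(2q_{n+10})$. This exceeds $\theta$ if $C_0$ is large,
because $q_{k+2}\ge2q_k$. Thus the $Y_j$ are disjoint.

Their fills are disjoint too. To see this, fix $j$, and take the union of the
$E_i$, $i<2Q$, with $\|(i-a-j)\alpha\|>\theta$. This set is connected, misses
$Y_j$, and meets every other $Y_{j'}$. It omits at most $Ce^{C\ell}$ of the
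pieces of $\Gamma_m$. By \eqref{near} and Lemma \ref{inside}, its diameter
exceeds $\xi$ for large $n$. So it lies outside $\fil Y_j$, and no two fills
are nested.

The domains $\fil Y_j$ are simply connected, and by \eqref{fill} $R$ maps
each into the next. This map is injective unless the target contains a
critical value, which happens for at most $2d-2$ indices. So $R^j$ is at most
$d^{2d-2}$-to-one on $Y_0$, for all $j\le2N$. Lemma \ref{area}, with $N'=N$,
gives $\area_N(Y_0)\le C$, with $C$ independent of $\ell$. By Lemma
\ref{LA}(b), $\dd_N(z,z')\le C\sqrt\ell$.
\end{proof}

\begin{proposition}\label{bound}
There is $L_0$ such that, for all large $n$ that are not free,
\[
\dd^{(n)}(x,D_n)\le L_0\quad\text{for all }x\in\textstyle\bigcup_{s\ge s_0}A_s .
\]
\end{proposition}

\begin{proof}
Let $H(k,\ell)$ be the following statement: for all large $n$ such that none
of $n,\dots,n+k$ is free, every $z\in D_{n+k}$ satisfies
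$\dd^{(n)}(z,D_n)\le\ell$. By Lemma \ref{inside}, \eqref{both}, the
monotonicity of $u_t$, and Proposition \ref{step}, $H(1,C_1)$ holds for some
$C_1\ge1$. Hence $H(k,C_1k)$ holds for every $k$. By Proposition
\ref{contract}, with $m=n+k$,
\begin{equation}\label{rec}
H(k,\ell),\quad H(k',\ell'),\quad k\ge C_0\ell',\quad \ell'\ge1
\ \Longrightarrow\ H\big(k+k',\,\ell+C_0\sqrt{\ell'}\big).
\end{equation}

Let $b$ be a large integer, and put $k_1=\lceil C_0C_1b\rceil$. Starting from
$H(k_1,C_1k_1)$, apply \eqref{rec} $b$ times with $(k',\ell')=(b,C_1b)$. We
obtain $H(k_0,L/2)$, where
\[
k_0=k_1+b^2,\qquad L=2\big(C_1k_1+bC_0\sqrt{C_1b}\big)\asymp b^{3/2}.
\]
Fix $b$ so large that $k_0\ge C_0L$ and $C_0\sqrt L\le L/2$. Now use
\eqref{rec} with $(k,\ell)=(k_0,L/2)$ and $\ell'=L$. By induction,
$H(ik_0,L)$ holds for all $i\ge1$. The threshold for $n$ does not depend on
$i$, since each step uses only the previous step, $H(k_0,L/2)$, and
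Proposition \ref{contract} with the same $L$. Therefore $H(k,L+C_1k_0)$ holds
for all $k$, with a single threshold.

If no level $m\ge n$ is free, then $x\in D_m$ for large $m$, and we are done.
Otherwise, let $m+1$ be the first free level after $n$. Then $x\in X_{m+1}$,
which is tame at level $m$. By Proposition \ref{step},
$\dd^{(m)}(x,D_m)\le C$, and the result again follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We have $R^{q_n}\to\mathrm{id}$ uniformly on compact subsets of $U$. So it is
enough to show, for each of the one or two components $K$ of $\pa U$, that
\begin{equation}\label{last}
|R^{q_n}(x)-x|\le\dist(x,K)+o(1),\quad\text{uniformly for }
x\in\textstyle\bigcup_{s\ge s_0}A_s .
\end{equation}
If $n$ is free or $x\in D_n$, then $x\in X_n^{1/2}$. In this case
\eqref{last} follows from Lemma \ref{tame}(a) and \eqref{usmall}.

Otherwise, Proposition \ref{bound} gives a closed curve $\gamma$ of
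$\sigma_{10q_n}$-length at most $L_0+1$, with $x\in\fil\gamma$, passing
through a point $z'\in\Gamma_n$. By \eqref{tiny} and \eqref{near}, the curves
$R^j(\gamma)$, $0\le j\le q_n$, are small, and their diameters tend uniformly
to $0$. By \eqref{fill}, both $|x-z'|$ and $|R^{q_n}(x)-R^{q_n}(z')|$ are
$o(1)$. Finally, $|R^{q_n}(z')-z'|=o(1)$, by Lemma \ref{tame}(a),
\eqref{usmall} and \eqref{near}. This proves \eqref{last}.
\end{proof}

\section{Maps with a completely invariant component}\label{s6}

To handle basins, we use three known results. Here a \emph{basin} is an
invariant Fatou component of attracting (possibly superattracting) or
parabolic type.
\begin{enumerate}
\item Repelling periodic points accessible from a basin are dense in its
boundary \cite[Theorem A and its Complement]{PZ}.
\item Every repelling periodic point is accessible from a completely
invariant basin \cite{P}.
\item If two Fatou components are completely invariant, then there are no
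other components \cite[\S9.4]{B}.
\end{enumerate}

\begin{proposition}\label{basin}
Let $\cO^\#$ be a completely invariant Fatou component, and let
$W\ne\cO^\#$ be a basin with $\pa W=\J$. Then $\F=\cO^\#\cup W$.
\end{proposition}

\begin{proof}
By the third result, it suffices to show that $W$ is completely invariant.
Suppose $R(W')=W$ for a component $W'\ne W$. Then $W'\ne\cO^\#$ and
$R(\pa W')=\J$. Apply Baire's theorem to the inverse branches of $R$ on a
disk that meets $\J$ and contains no critical value. We find an open disk $B$
with $\emptyset\ne\J\cap B\subset\pa W'$.

The component $\cO^\#$ is a basin, since $R$ has degree $d$ on it. So there
are distinct points $p_1\in\J\cap B$ and $p_2\in\J$, each accessible from
both $W$ and $\cO^\#$. Join them by an arc in $W$ and by an arc in $\cO^\#$,
forming a Jordan curve $\gamma$. On each side of $\gamma$, arbitrarily near
$p_1$, there is a connected set meeting both $W$ and $\cO^\#$. So each side
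contains a point of $\J\cap B\subset\pa W'$. But $W'$ is connected and misses
$\gamma$, so $\pa W'$ misses one of the sides. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $U$ be a rotation domain of period $k$. By Corollary \ref{cor}, $R^k$
is injective on $\pa U$. It is not injective on $\J$. Hence $\pa U\ne\J$, and
\eqref{dich} applies.

(ii) Let $\cO^\#$ be completely invariant under an iterate of $R$. Then
$\pa\cO^\#=\J$ \cite[Theorem 5.2.1]{B}. Suppose $\cO\ne\cO^\#$ and
$\lambda(\pa\cO)\ne0$. By Sullivan's theorem, we can choose $k$ so that
$\cO^\#$ is completely invariant under $R^k$ and $W=R^k(\cO)$ is invariant
under $R^k$. Then $W\ne\cO^\#$. By \eqref{dich}, $\pa W=\J$, and by (i), $W$
is a basin of $R^k$. Proposition \ref{basin}, applied to $R^k$, shows that
$\F$ has only two components, contrary to hypothesis.

Thus $\cO_1=\cO^\#$ is the only component whose boundary has positive
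measure. The component $R(\cO_1)$ also has boundary $\J$, so
$R(\cO_1)=\cO_1$. If $\cO_1$ is completely invariant under $R^k$, it follows
that $R^{-1}(\cO_1)\subset R^{-k}(\cO_1)=\cO_1$.
\end{proof}

\appendix
\section{Examples}

\noindent{\bf Example 1.} Let $\alpha$ be a Brjuno number, and let
\[
R(z)=e^{2\pi i\alpha}z+a_2z^2+\dots+a_dz^d,\qquad a_d\ne0 .
\]
There is a Siegel disk at $0$, so $\F$ has infinitely many components and $R$
is not geometrically finite. The Julia set can be connected without being
locally connected, as in Herman's quadratic examples with no critical point
on the boundary of the Siegel disk. For all choices of the coefficients,
Corollary \ref{poly} gives $\lambda(\pa\cO)=0$ for every bounded Fatou
component $\cO$.

\medskip
\noindent{\bf Example 2.} Let $\alpha,\beta$ be Brjuno numbers with
$\alpha+\beta\notin\mathbb Z$, and let
\[
R(z)=z\,\frac{z+e^{2\pi i\alpha}}{1+e^{2\pi i\beta}z}.
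\]
This quadratic map has Siegel disks at $0$ and $\infty$. By the
Fatou--Shishikura inequality \cite{S}, it has no other periodic Fatou
components. By Theorem \ref{main}(i), every Fatou boundary is a null set. So
$\lambda$-almost every point of $\J$ lies on the boundary of no Fatou
component, and Makienko's conjecture holds for $R$. The same reasoning
applies to any rational map whose periodic Fatou components are all rotation
domains.

\end{document}
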